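\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\renewcommand{\P}{\mathbb P}
\renewcommand{\d}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Dis}{\operatorname{Dis}}
\def\nab{\nabla}\def\De{\Delta}\def\les{\lesssim}\def\ep{\epsilon}
\def\la{\lambda}\def\La{\Lambda}\def\Ga{\Gamma}\def\om{\omega}
\def\cS{\mathfrak S}\def\cD{\mathfrak D}\def\m{\mathfrak m}
\def\F{\mathcal F}\def\Q{\mathcal Q}\def\B{\mathcal B}\def\M{\mathcal M}
\def\E{\mathcal E}\def\W{\mathcal W}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

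\title[Threshold theorem]{The threshold theorem for the incompressible Schr\"odinger flow in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The incompressible Schr\"odinger flow couples the Navier--Stokes equations to a Schr\"odinger map into the sphere. It is energy critical in the plane, and the map itself is not damped.

We prove that smooth data with localized vorticity and energy below $4\pi$ give global solutions which scatter. No symmetry or smallness is assumed, and $4\pi$ is optimal. The same statement is false for Schr\"odinger maps without the fluid. The proof uses concentration compactness and a virial identity for those Schr\"odinger maps which leave the fluid at rest.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\d_tu+u\cdot\nab u+\nab P=\De u-\div(\nab\phi\odot\nab\phi),\qquad \div u=0,\\
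&\d_t\phi+u\cdot\nab\phi=\phi\times\De\phi,\\
&(u,\phi)|_{t=0}=(u_0,\phi_0)
\end{aligned}\right.
\end{equation}
on $\R^2$. The unknowns are a velocity $u$, a pressure $P$ and a magnetization $\phi$ with values in $\S^2$, and $(\nab\phi\odot\nab\phi)_{lm}=\d_l\phi\cdot\d_m\phi$. This is magnetoelasticity \cite{Br} with elasticity and Gilbert damping left out. It is also a viscous relative of the fluid model of Chern et al.\ \cite{Ch}.

Huang \cite{H} constructed local solutions. Huang and Zhao \cite{HZ} proved global regularity and scattering for small localized data in three dimensions. Huang, Sun and Zhao \cite{HSZ} recently did so in two dimensions, with sharp asymptotics. Both global results are perturbative.

For planar Schr\"odinger maps without the fluid, global regularity at small energy is due to Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT1}. Large data have been treated under radial symmetry \cite{GK}, and under equivariance below the energy $4\pi$ of the first harmonic map \cite{BIKT2}. Blow-up occurs just above that energy \cite{MRR,Pe}. Without symmetry there are conditional results \cite{Sm1,DS}, and global regularity below $4\pi$ is open. Scattering below $4\pi$ is false: Wei \cite{We} and Chung and Han \cite{CH} found solitary waves in that range.

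We show that, once the viscous fluid is present, both global regularity and scattering hold below $4\pi$.

\subsection{The main theorem}
Smooth solutions conserve $\|\phi-Q\|_{L^2}$, for $Q\in\S^2$, and satisfy
\[
E(t)+\int_0^t\|\nab u\|_{L^2}^2\,dt'=E(0),\qquad E=\tfrac12\|u\|_{L^2}^2+\tfrac12\|\nab\phi\|_{L^2}^2 .
\]
The energy is invariant under the scaling $(\la u,\phi)(\la^2t,\la x)$.

\begin{thm}[Global regularity and scattering below the threshold]\label{main}
Let $u_0,\ \phi_0-Q\in H^\infty(\R^2)$, with $|\phi_0|=1$, $\div u_0=0$ and $\langle x\rangle\curl u_0\in L^1$. Let $(u,\phi)$ be the maximal smooth solution of \eqref{sys}, defined on $[0,T_*)$. Assume that $E(0)<4\pi$, or more generally that
\begin{equation}\label{sub}
\limsup_{t\to T_*}\tfrac12\|\nab\phi(t)\|_{L^2}^2<4\pi .
\end{equation}
Then $T_*=\infty$, and for every $k\ge0$
\[
\|\nab\phi\|_{L^4([0,\infty)\times\R^2)}+\sup_{t\ge0}\|(u,\phi-Q)(t)\|_{H^k}<\infty .
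\]
As $t\to\infty$, we have $\|u(t)\|_{H^k}+\|\phi(t)-Q\|_{L^\infty}\to0$. There are an orthonormal basis $v_\infty,w_\infty$ of $T_Q\S^2$ and $\psi_+\in H^\infty(\R^2;\mathbb C^2)$ such that
\begin{equation}\label{scat}
\lim_{t\to\infty}\|\nab\phi(t)-v_\infty\Re e^{it\De}\psi_+-w_\infty\Im e^{it\De}\psi_+\|_{H^k}=0 .
\end{equation}
\end{thm}

\begin{rem}
The constant $4\pi$ is optimal. There are admissible data of degree one with energy arbitrarily close to $4\pi$, and their evolution cannot converge uniformly to $Q$. We do not decide whether such solutions blow up in finite time.
\end{rem}

\subsection{Main ideas}
We bound $\nab\phi$ in $L^4_{t,x}$ by concentration compactness, in the spirit of \cite{KM,KTV}. The total dissipation is finite, so the fluid is at rest in every weak limit taken near $T_*$. Three problems remain.

\emph{1. Maps which leave the fluid at rest.} The energy current of a Schr\"odinger map obeys a balance law with a source term \cite{Sm2}. We observe that the source equals $2T\div T$, where $T$ is the traceless stress. If the fluid stays at rest, then $\div T$ is a gradient. The source is then a divergence, and the resulting virial identity is coercive. We exploit it with long-time estimates and an interaction Morawetz inequality, following the method of Dodson \cite{D1,D2}; see also \cite{CKSTT}.

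\emph{2. Fast wave packets.} A fast packet dissipates almost no energy, yet it is affected at leading order by the flow it creates. Its envelope obeys a Davey--Stewartson equation, in place of the cubic equation behind the solitary waves of \cite{We,CH}. We show that this equation scatters at all energies below $4\pi$. Closely related equations were treated by Rosenzweig \cite{Ro}.

\emph{3. The transport term.} This term is not a perturbation of the free flow. Its high frequencies are handled by local smoothing against slowly moving densities, a variant of the density--flux method of \cite{PV,IT}. Here we use the corrected velocity of \cite{HSZ}. Its low frequencies are put into the linear flow and treated with wave packets, as in \cite{KT,JKV}.

\subsection{Notations}
Implicit constants may depend on the solution fixed in Theorem \ref{main}, but not on the time interval. We write $\|\cdot\|_r$ for the $L^r$ norm in all variables of a function, $\P$ for the Leray projection, and $\M$ for the spatial maximal function.

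The letters $\la,\mu,\nu,N,M$ denote dyadic frequencies, and $f_\mu=P_\mu f$. The symbol of $P_{\le\mu}$ equals $1$ for $|\xi|\le\mu$ and vanishes for $|\xi|\ge2\mu$. A sum of boundedly many pieces near $\mu$ is written $f_{\sim\mu}$.

Fix a radial $G\sim\langle x\rangle^{-10}$ with Fourier support in the unit ball, and put $G_\mu=\mu^2G(\mu\,\cdot)$. Then $G_\mu*G_\nu\les G_{\min(\mu,\nu)}$. If $f$ has frequency $\les\mu$, then $|\nab^kf|^r\les\mu^{kr}G_\mu*|f|^r$ for $r=1,2$. Finally,
\[
\|f\|_*=\sup\|f\|_{L^1_{x_1}L^\infty_{x_2}},\qquad \varkappa_{\mu\la}=\min(\mu/\la,\la/\mu)^{1/4},
\]
where the supremum is over all orthonormal coordinates.

\subsection{Outline}
Section 2 fixes the gauge and derives the momentum identity. Section 3 contains the linear estimates and states two main propositions. Sections 4 and 5 treat the drift and the profile decomposition. Sections 6 and 7 prove the propositions and the theorem.

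\section{The differentiated equations}

By \cite{H}, data in $H^k\times(Q+H^{k+1})$, $k\ge3$, have a unique solution in this class for a time depending only on their $H^3\times H^4$ norm.

Since $u_0\in L^2$, its curl has mean zero. Hence $\mu\|P_\mu u_0\|_1\les\min(1,\mu)$. The stresses are bounded in $L^1_x$, so Duhamel's formula gives
\begin{equation}\label{uL1}
\mu\|u_\mu(t)\|_1\les\min(1,\mu+\mu^2t).
\end{equation}
This bound survives a shift of the time origin. By \eqref{sub} we may therefore assume $\sup_t\|\nab\phi(t)\|_2^2<m_0<8\pi$.

Let $e=v+i\,\phi\times v$, where $v$ is a smooth unit tangent field along $\phi$. With $\d_0=\d_t$, define $\psi_\alpha$ and $A_\alpha$ by
\begin{equation}\label{frame}
\d_\alpha\phi=\Re(\bar e\psi_\alpha),\qquad \d_\alpha e=-\phi\psi_\alpha-iA_\alpha e .
\end{equation}
Put $D_\alpha=\d_\alpha+iA_\alpha$ and $F_{\alpha\beta}=\Im(\psi_\alpha\bar\psi_\beta)$. Then $D_\alpha\psi_\beta=D_\beta\psi_\alpha$ and $\d_\alpha A_\beta-\d_\beta A_\alpha=F_{\alpha\beta}$. We write $\psi=(\psi_1,\psi_2)$, $A=(A_1,A_2)$ and
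\[
\rho=|\psi|^2,\quad q=F_{12},\quad\tau=D_l\psi_l,\quad T_{lm}=\Re(\psi_l\bar\psi_m)-\tfrac12\rho\delta_{lm},\quad p=\De^{-1}\d_l\d_mT_{lm}.
\]
Thus $\div T=\Re(\tau\bar\psi)$. The equation for $\phi$ reads $\psi_0=i\tau-u\cdot\psi$, so $(F_{01},F_{02})=\div T-qu^\perp$, where $u^\perp=(-u_2,u_1)$.

\begin{lemma}[Coulomb gauge]
There is a frame with $A=\nab^\perp\De^{-1}q$ and $A_0=-p+\De^{-1}\div(qu^\perp)$. At each time $\|A\|_4\les\|\psi\|_4$, and $A$ and all its dilates $\ell A(\ell\,\cdot)$ satisfy
\begin{equation}\label{Abd}
\|A\|_2+\sum_\mu\|A_\mu\|_*\le C_0(m_0).
\end{equation}
\end{lemma}
\begin{proof}
The proposed connection has curvature $F$. It therefore differs from the connection of any frame by a gradient, which we remove by a rotation.

For the bounds we use a device of M\"uller and \v Sver\'ak \cite{MS}. As $\|q(t)\|_1\le m_0/2$, the map $\phi(t)$ omits an open set of area at least $4\pi-m_0/2$. Choose a smooth $h$ supported there, with $0\le h\les1$ and $\int h=4\pi$. The Green function of $\S^2$ gives a one-form $\alpha$ with $d\alpha=(h-1)\,d\mathrm{Area}$ and $|\alpha|\les1$. Then $A=\P\phi^*\alpha$, which proves the $L^2$ and $L^4$ bounds.

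Next, $A=\frac12\P\Im(e\cdot\nab\bar e)$. Telescoping and discarding gradients, we get
\begin{equation}\label{anu}
A=\P\sum_\nu a_\nu,\qquad a_\nu=\tfrac12\Im\big(e_\nu\cdot\nab(\bar e_{\le\nu}+\bar e_{<\nu})\big),\qquad |a_\nu|\les\nu^{-1}G_\nu*|\nab e_{\le2\nu}|^2 .
\end{equation}
Only $\nu\gtrsim\mu$ contribute to $A_\mu$. We have $|\nab e_{\le\nu}|^2\les\sum_{\la\le\nu}(\nu/\la)^{1/4}|\nab e_\la|^2$ and $\|G_\mu*|\nab e_\la|^2\|_*\les\min(\mu,\la)\|\nab e_\la\|_2^2$. Hence $\|A_\mu\|_*\les\sum_\la\varkappa_{\mu\la}\|\nab e_\la\|_2^2$, which is summable.
\end{proof}

For a real divergence free field $b$, put $L_b=i\d_t+\De+ib\cdot\nab$. Differentiating the formula for $\psi_0$, as in \cite{HZ}, we obtain
\begin{gather}
D_1\psi_2=D_2\psi_1,\qquad \div A=0,\qquad\curl A=q,\label{con}\\
\d_tA=\P(\div T-qu^\perp),\qquad(\d_t-\De)u=-\P\div(T+u\otimes u),\label{Au}\\
L_b\psi=V\psi,\qquad b=u+2A,\qquad V=V^0+V^u,\label{psi}
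\end{gather}
where
\[
(V^0\psi)_m=(|A|^2-p)\psi_m+iF_{lm}\psi_l,\qquad (V^u\psi)_m=\big(u\cdot A+\De^{-1}\div(qu^\perp)\big)\psi_m-i\d_mu\cdot\psi .
\]
The matrix $V^0$ is Hermitian. For an interval $J$ put
\[
\Ga(J)=\|\psi\|^4_{L^4(J\times\R^2)},\qquad\Dis(J)=\|\nab u\|^2_{L^2(J\times\R^2)}\les1 .
\]
Since $\|u\|_4^4\les\Dis$, we have
\begin{equation}\label{Vbd}
\|\nab b\|_2+\|V\|_{L^2+L^{4/3}_tL^4_x}\les(\Ga+\Dis)^{1/2}.
\end{equation}
The part $V^u$ tends to zero in this norm if $\Dis\to0$ while $\Ga$ stays bounded.

\begin{lemma}[Momentum identity]\label{mom}
Let $\psi$ be a regular solution of \eqref{con}--\eqref{psi} with $u=0$, so that $\div T=\nab p$. Put $j=\Im(\bar\psi_mD\psi_m)$. Then $\d_tj+\div S=0$, where
\begin{gather*}
S_{kl}=2\Re(\overline{D_k\psi}\cdot D_l\psi)-2pT_{kl}+(p^2-2q^2-\tfrac12\De\rho)\delta_{kl},\\
\operatorname{tr}S=2|\tau|^2+2p^2-2\De p .
\end{gather*}
\end{lemma}
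\begin{proof}
The equation is $iD_0\psi_m+D_lD_l\psi_m=iF_{lm}\psi_l$, and $iF_{lm}\psi_l\bar\psi_m=-2q^2$. The usual computation of the Lorentz force gives
\[
\d_tj_k+2\d_l\Re(\overline{D_k\psi}\cdot D_l\psi)=\d_k(\tfrac12\De\rho+q^2)+\rho(\div T)_k+2F_{lk}j_l .
\]
By \eqref{con}, $j_l=\d_mF_{lm}+\Im(\tau\bar\psi_l)$. Also $2F_{lk}\d_mF_{lm}=\d_kq^2$. Taking the real part of $(\psi_l\bar\psi_k)(\tau\bar\psi_l)=\rho\tau\bar\psi_k$, we find
\begin{equation}\label{alg}
\rho(\div T)_k+2F_{lk}\Im(\tau\bar\psi_l)=2(T\div T)_k .
\end{equation}
If $\div T=\nab p$, then $2T\div T=\div(2pT-p^2I)$. The trace formula follows from the Bochner identity $\frac12\De\rho=|D\psi|^2+\De p-|\tau|^2-2q^2$.
\end{proof}

\section{Function spaces and the main propositions}

\subsection{Local smoothing}
Let $Y=L^\infty_tL^2_x\cap L^4_{t,x}$ and $Y'=L^1_tL^2_x+L^{4/3}_{t,x}$. For a speed $v>0$ and a function $m(t,y)$ on $J\times\R$, define
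\[
[m]_v=\inf\{\|H\|_\infty:\ \d_yH\ge0,\ \ \d_tH+v\d_yH\ge v|m|\}.
\]
Taking suprema over orthonormal coordinates, put
\[
\|g\|_{X_v}=\sup\big[\sup\nolimits_{x_2}|g|\big]_v,\qquad\|g\|_{X^1_v}=\sup\Big[\int|g|\,dx_2\Big]_v .
\]
These norms are monotone, translation invariant, and subadditive in $J$. We have
\begin{equation}\label{X1}
[m]_v\le\|m\|_{L^1_yL^\infty_t},\qquad[m]_v\le v\|m\|_{L^1_tL^\infty_y},\qquad v\int|m(t,y+v't)|\,dt\le2[m]_v\quad(v'\ge v).
\end{equation}
For $g\ge0$ we also have $\|G_\mu*g\|_{X_v}\les\mu\|G_\mu*g\|_{X^1_v}$.

Suppose that $f$ has frequency $\les\la$, that $|b|+\mu\les\la$, and that $v\ge C\la$. Then
\begin{equation}\label{X2}
\|G_\mu*|f|^2\|_{X^1_v}\les\|f\|^2_{L^\infty L^2}+\|G_\mu*\Im(L_bf\cdot\bar f)\|_1 .
\end{equation}
Indeed, $m=\int G_\mu*|f|^2dx_2$ satisfies $\d_tm+\d_y\jmath=h$, where $|\jmath|\le vm/2$ and $\|h\|_1$ is controlled by the last term. Take $H=2\int^ym+2\int^t\|h\|_{L^1_y}$.

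The local smoothing norms are
\[
\|f\|^2_{LS_N}=\sup_{\|g\|_{X_{N/10}}\le1}N\iint|g||f|^2,\qquad\|f\|_{LS}^2=\sum_N\|f_N\|^2_{LS_N},\qquad Z=Y\cap LS .
\]
Put $v_N=N/1000$, and fix a small dyadic constant $c$. Split $P_N=\sum_\om P_{N\om}$ smoothly into eight sectors of aperture at most $\pi/2$. All drifts below satisfy $\|b_\mu\|_\infty\les\mu$.

\begin{lemma}\label{LS}
Let $f\in Y$ and $\F_{N\om}=L_{b_{<cN}}f_{N\om}$. Then, for any $t_0$,
\begin{gather}
\sum_{N,\om}\iint|\F_{N\om}||g_{N\om}|\les\big(\|L_bf\|_{Y'}+\|\nab b\|_2\|f\|_4\big)\|g\|_Y,\label{LS1}\\
\|f_N\|^2_{L^\infty L^2}+\|f_N\|^2_{LS_N}\les\|f_N(t_0)\|_2^2+\sum_\om\|\F_{N\om}\cdot\bar f_{N\om}\|_1 .\label{LS2}
\end{gather}
\end{lemma}
\begin{proof}
As $\div b=0$, the usual commutator estimate gives
\[
|\F_{N\om}-P_{N\om}L_bf|\les\M(\nab b)\,\M f_{\sim N}+\sum_{\nu\ge cN}\frac N\nu\,\M\big(\nu|b_\nu|\,\M f\big).
\]
The square function and Fefferman--Stein inequalities yield \eqref{LS1}.

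For \eqref{LS2}, write $h=f_{N\om}$ and choose coordinates with $\xi_1\ge N/3$ on its Fourier support. Let $H(t,x_1)$ be associated with the weight. Since $|h|^2\les G_{cN}*|h|^2$, we may convolve the weight and $H$ with $G_{cN}$. Then $w=\d_1H\ge0$ is slowly varying on the scale $(cN)^{-1}$.

On the Fourier support of $h$, write $-i\d_1=\frac3{10}N+NR^2$ with a smooth real multiplier $R$. The operator $w^{-1/2}[R,w]w^{-1/2}$ has norm $O(c)$. Hence $\int w\Im(\bar h\d_1h)\ge\frac N4\int w|h|^2$. As $|b_{<cN}|\le N/100$, it follows that
\[
\frac d{dt}\int H|h|^2\ge\int\Big(\d_tH+\frac N{10}\d_1H\Big)|h|^2-2\|H\|_\infty\int|\F_{N\om}\cdot\bar h| .
\]
Integrate this inequality and the mass identity for $h$.
\end{proof}

\begin{lemma}\label{drift}
Let $b'=\sum b_\mu$, summed over any set of frequencies. Suppose that, for each $N$, the terms with $\mu<cN$ add up to $s^N+r^N$. Then
\[
\Big|\iint b'\cdot\nab f\,\bar g\Big|\les\sup_N\|s^N\|_{X_{v_N}}\|f\|_{LS}\|g\|_{LS}+\big(\|\nab b\|_2+\|Nr^N\|_{\ell^2L^2}\big)\|f\|_4\|g\|_4 .
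\]
\end{lemma}
\begin{proof}
The integral equals $\sum_N\iint(s^N+r^N)\cdot\nab f_N\,\bar g_{\sim N}+\sum_\mu\iint b_\mu\cdot\nab f_{\le\mu/c}\,\bar g$. For $s^N$, apply Cauchy--Schwarz with the weight $|s^N|$. For the other terms, use square functions.
\end{proof}

\begin{cor}\label{lin}
Suppose that $b_{<cN}=s^N+r^N$ with $\|s^N\|_{X_{v_N}}\le B$, and that $\|\nab b\|_2+\|Nr^N\|_{\ell^2L^2}$ is small in terms of $B$. Then $\|f\|_Z\les_B\|f(t_0)\|_2+\|L_bf\|_{Y'}$ for $f\in Y$.
\end{cor}
\begin{proof}
For $b=0$ this follows from the Strichartz estimates and Lemma \ref{LS}. In general, test $f$ against solutions of the free inhomogeneous equation. Lemma \ref{drift} gives $\|f\|_Y\les\|f(t_0)\|_2+\|L_bf\|_{Y'}+B\|f\|_{LS}$. Insert Lemma \ref{LS} and absorb.
\end{proof}

\subsection{The main propositions}
Two classes of limits occur. Both consist of functions in $C(I;L^2)\cap L^4_{\rm loc}(I;L^4)$, on some interval $I$, with mass $\m(\psi)=\|\psi(t)\|_2^2\le m_0$.

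The class $\cS$ consists of the solutions of \eqref{con} and
\[
L_{2A}\psi=V^0\psi,\qquad\div T=\nab p,
\]
where $A$ is independent of time and obeys \eqref{Abd} together with its dilates. The class $\cD$ consists of the scalar solutions of
\begin{equation}\label{DS}
i\d_t\psi+\De\psi=-\tfrac12\E(|\psi|^2)\psi,\qquad\E=\d_1^2\De^{-1}.
\end{equation}
For distributional solutions in $Y$, continuity in $L^2$ follows from Lemma \ref{LS}. Mass is conserved, since the potential is Hermitian and $[P_{\le N},b\cdot\nab]\psi\to0$ in $L^{4/3}$.

\begin{lemma}\label{slow}
Let $\psi_n$ be elements of $\cS$, or rescaled translates of our solution with $\Dis\to0$. Suppose that their intervals converge to a nondegenerate interval and that $\Ga$ is bounded. Then a subsequence converges to an element of $\cS$. The convergence holds in $L^r_{\rm loc}$ for $r<4$, and weakly in $L^2_x$ locally uniformly in time.
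\end{lemma}
\begin{proof}
By Lemma \ref{LS}, $\psi_n$ is bounded in $L^2_tH^{1/4}_{\rm loc}$. The equations and the Aubin--Lions lemma give local compactness of $\psi_n$ and $A_n$, while $u_n\to0$ in $L^4$. So we can pass to the limit in \eqref{con}--\eqref{psi}. The two equations \eqref{Au} give $\P\div T=0$ and $\d_tA=0$. Fatou's lemma gives \eqref{Abd}.
\end{proof}

\begin{prop}[Bounds for the limit equations]\label{P1}
Every $\psi\in\cS\cup\cD$ satisfies $\|\psi\|_4^4\les\m(\psi)^2$.
\end{prop}

\begin{prop}[Bound at late times]\label{P2}
There is a constant $K_*$ with the following property. Let $I_n=[a_n,b_n]\subset[0,T_*)$ with $a_n\to T_*$. Suppose that, for some $K<\infty$, every interval $J\subset[a_n/2,b_n]$ with $|J|\le|I_n|$ has $\Ga(J)\le K$. Then $\limsup\Ga(I_n)\le K_*$.
\end{prop}

The point of Proposition \ref{P2} is that $K_*$ does not depend on $K$.

\section{Estimates for the drift}

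Put $\Psi=(\psi,A,u)$. Let $\F_{\la\om}$ be as in Lemma \ref{LS} for $f=\psi$. With all norms taken on $J$, define
\[
d_\la(J)=\|\Psi_\la\|^2_{L^\infty L^2}+\sum_\om\|\F_{\la\om}\cdot\bar\psi_{\la\om}\|_1+\big\|\d_t|(A,u)_\la|^2\big\|_1+\|\nab u_\la\|_2\|\nab(A,u)_{\sim\la}\|_2 .
\]
Lemma \ref{LS}, \eqref{Vbd} and \eqref{Au} give
\begin{equation}\label{dsum}
\sum_\la d_\la(J)\les1+\Ga(J).
\end{equation}
Fix $a\ge\min(1,T_*/2)$ and an interval $J\subset[a,T_*)$. For a function $h$ of intervals, set
\[
J^\sigma=[\inf J-\sigma,\sup J]\cap[a/2,T_*),\qquad\langle h\rangle_\mu=\int_0^\infty e^{-c\sigma}h(J^{\sigma/\mu^2})\,d\sigma .
\]

\begin{prop}\label{split}
For $\mu<cN$ there is a splitting $b_\mu=s^N_\mu+r^N_\mu$, depending on $a$, into real divergence free fields of frequency $\sim\mu$. On $J$ it satisfies
\begin{gather}
\|s^N_\mu\|_{X_{v_N}}\les\iota_\mu+\sum_\la\varkappa_{\mu\la}\langle d_\la\rangle_\mu+\frac\mu N\langle\Ga\rangle_\mu,\qquad\sum_\mu\iota_\mu\les1,\label{s1}\\
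\|Nr^N_\mu\|_{L^\infty_tL^1_x}\les1,\qquad\sum_N\sum_{\mu\ge\mu_0}\|Nr^N_\mu\|_2^2\les\langle\Ga\rangle_{\mu_0}.\label{r1}
\end{gather}
For $N/4\le|\xi|\le4N$, $\mu R\ge1$ and any $x_0$, we also have
\begin{equation}\label{s2}
N\iint_{|x-x_0-2t\xi|\le R}|s^N_\mu|\les R^2(\mu R)^{-1/2}\langle1+\Ga\rangle_\mu .
\end{equation}
\end{prop}
\begin{proof}
\emph{The connection.} Put $L=cN$. Write $A_\mu=s^A_\mu+r^A_\mu$, according as $\nu\le L$ or $\nu>L$ in \eqref{anu}. At each time $\|a_\nu\|_1\les\nu^{-1}$ and $\sum\nu^2\|a_\nu\|_2^2\les\|\nab e\|_4^4\les\|\psi\|_4^4$. So $r^A$ obeys \eqref{r1}.

By \eqref{frame}, $\nab e$ is a product of $g=(\phi,e)$ and $(\psi,A)$. For $\la\gg\nu$, only $g_{\sim\la}$ contributes to $P_{\le2\nu}(g\Psi_\la)$, and $\|g_{\sim\la}(t)\|_2\les\la^{-1}$. By Cauchy--Schwarz,
\[
|P_{\le2\nu}(g\Psi_\la)|^2\les\min(1,\nu/\la)^2\,G_\nu*|\Psi_\la|^2 .
\]
We use this for $\la\le64L$ and keep the higher frequencies together. Summing \eqref{anu} over $\mu\les\nu\le L$ gives
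\begin{equation}\label{maj}
\mu|s^A_\mu|\les\sum_{\la\le64L}(\mu/\la)^{1/4}G_\mu*|\Psi_\la|^2+G_\mu*\Omega,\qquad\Omega=|g_{>L}|^2|(\psi,A)_{>64L}|^2 .
\end{equation}
Here $\|\Omega\|_1\les N^{-2}\Ga$. Apply \eqref{X2} to $\psi_{\la\om}$, and \eqref{X1} to $(A,u)_\la$. For $c$ small we get
\[
\|G_\mu*|\Psi_\la|^2\|_{X^1_{v_N}}\les d_\la,\qquad\|G_\mu*|\Psi_\la|^2\|_{X_{v_N}}\les\min(\mu,\la)d_\la .
\]
Also $\|G_\mu*\Omega\|_{X_{v_N}}\les N\mu^2\|\Omega\|_1$. This proves \eqref{s1} for $s^A$.

By \eqref{X1}, $N$ times the integral of $G_\mu*|\Psi_\la|^2$ over the region in \eqref{s2} is $\les R\min(1,\la R)d_\la$. Summing in $\la$ proves \eqref{s2} for $s^A$.

\emph{The fluid.} We have $b=A+(u+A)$. Adding the equations \eqref{Au} cancels the stress:
\[
(\d_t-\De)(u+A)=-\De A-\P\big(\div(u\otimes u)+qu^\perp\big).
\]
Apply Duhamel's formula from time $a/2$. At frequency $\mu$, the heat kernel at time $\sigma$ is $\les e^{-c\mu^2\sigma}G_\mu$. Define
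\[
r^N_\mu=r^A_\mu-\int_{a/2}^te^{(t-t')\De}\De r^A_\mu(t')\,dt',\qquad s^N_\mu=b_\mu-r^N_\mu .
\]
By translation invariance, the Duhamel integrals of $\De s^A_\mu$ and $\De r^A_\mu$ obey the required bounds.

Consider the nonlinear terms. Their part with inputs of frequency $\les\mu$ is bounded by $\mu$ times the right side of \eqref{maj}, so it is treated like $\De s^A_\mu$. The rest has $L^1_{t,x}$ norm $\les\sum_{\la\ge\mu}d_\la/\la$. Its Duhamel integral thus has $L^1_xL^\infty_t$ norm $\les\sum_{\la\ge\mu}\langle d_\la\rangle_\mu/\la$, which suffices by \eqref{X1} and Bernstein's inequality.

The free term has $L^1_xL^\infty_t$ norm $\les\mu^{-1}$. Its contribution to \eqref{s1} is
\[
\iota_\mu=e^{-c\mu^2a/2}\big(\mu\|u_\mu(a/2)\|_1+\|A_\mu(a/2)\|_*\big),
\]
which is summable by \eqref{uL1} and \eqref{Abd}.
\end{proof}

Call a sequence of solutions of $L_b\psi=V\psi$ on $[0,1]$ \emph{admissible} if the following hold uniformly.
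\begin{enumerate}
\item[(H1)] The norms $\|\psi\|_Y$, $\|b\|_{L^\infty L^2}$ and the left side of \eqref{Vbd} are bounded.
\item[(H2)] For $\mu\le1$, the quantity $\mu\|b_\mu\|_{L^1_xL^\infty_t}$ is bounded.
\item[(H3)] For $1<\mu<cN$ there is a splitting $b_\mu=s^N_\mu+r^N_\mu$ as above, with $\|s^N_\mu\|_\infty\les\mu$. The sums $\sum_\mu\|s^N_\mu\|_{X_{v_N}}$ and $\sum_{N,\mu}\|Nr^N_\mu\|_2^2$ are bounded, and the left side of \eqref{s2} is $O(R^2(\mu R)^{-1/2})$.
\end{enumerate}
Sequences in $\cS$ or $\cD$ with bounded $\Ga$ are admissible, with $r^N_\mu=0$.

The sequence in Proposition \ref{P2} is also admissible once $I_n$ is rescaled to $[0,1]$. Indeed, (H3) follows from Proposition \ref{split} and \eqref{dsum}. Condition (H2) follows from \eqref{uL1}, $\|q(t)\|_1\les1$, and the bound $\|\d_tb_\mu\|_1\les\mu+\|qu\|_1$. Here $\|qu\|_1\les\Ga^{1/2}$.

\section{Profile decomposition}

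In this section constants may depend on the bounds in (H1)--(H3).

\subsection{The flow with a smooth drift}
Let $\beta$ be a drift of frequency at most $\ep\le2$ which obeys (H2). Let $U(t,t')$ be the unitary flow of $L_\beta f=0$; we call its solutions \emph{waves}. Rescaling a subinterval to $[0,1]$ preserves these assumptions.

Fix a Schwartz function $\varphi$. For $z=(x_0,\xi)$, put
\[
\varphi_z=e^{ix\cdot\xi}\varphi(x-x_0),\qquad\theta_z(t)=\int_0^t\xi\cdot\beta(t',x_0+2t'\xi)\,dt' .
\]

\begin{lemma}\label{packet}
For $0\le t\le1$ we have $|\nab_z\theta_z|\les\ep$ and
\[
U(t,0)\varphi_z=e^{-i\theta_z(t)}\big(e^{it\De}\varphi_z+\ep\,e^{ix\cdot\xi}\varphi^{z,t}(x-x_0-2t\xi)\big),
\]
where the $\varphi^{z,t}$ lie in a bounded set of Schwartz functions.
\end{lemma}
\begin{proof}
After a Galilean transformation the equation is $L_{\tilde\beta}f=\xi\cdot\tilde\beta f$, where $\tilde\beta=\beta(t,x+x_0+2t\xi)$. Put $\Theta=\int_0^t\xi\cdot\tilde\beta\,dt'$. By (H2), the integral of $\sup_t|\nab^k\beta_\mu|$ over any line is $\les\mu^k$. Hence $|\nab^k\Theta|\les\ep$ for $k\ge1$, and likewise $|\nab_z\theta_z|\les\ep$.

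The function $e^{i\Theta}f$ solves the free equation with a symmetric first order perturbation. Its coefficients are $O(\ep)$ with all spatial derivatives. Weighted energy estimates finish the proof.
\end{proof}

Write the identity as a superposition of the projections onto the $\varphi_z$. The lemma then shows that $U(1,0)$ has a bounded kernel. By scaling, $\|U(t,t')\|_{L^1\to L^\infty}\les|t-t'|^{-1}$. So waves satisfy the Strichartz estimates, and they lie in $Z$ by Lemma \ref{LS}.

Let $V^2_\beta$ be the space of right continuous $f$ such that $U(0,t)f(t)$ is bounded and has finite quadratic variation in $L^2$. It embeds in $L^3_tL^6_x$ \cite{KT,HHK}. Stopping times and interpolation give the following fact.
\begin{equation}\label{step}
\parbox{0.85\textwidth}{If $\|f\|_{V^2_\beta}\le1$, then $f$ is within $O(\eta^{1/4})$ in $L^4$ of a function consisting of $O(\eta^{-2})$ consecutive pieces of waves, each starting from a value of $f$.}
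\end{equation}

To bound a quadratic variation, one tests against $g=\sum1_{[t_i,t_{i+1})}g_i$, where the $g_i$ are waves with $\sum\|g_i(0)\|_2^2\le1$. Such $g$ are bounded in $Z$. Lemmas \ref{LS} and \ref{drift} therefore show that \emph{an admissible sequence is bounded in $Z$ and in $V^2_\beta$, with $\beta=b_{\le1}$.}

A \emph{tube} of radius $\ell$ is a set
\[
\{t_0\le t\le t_0+\ell^2,\ |x-x_0-2(t-t_0)\xi|\le\ell\},\qquad[t_0,t_0+\ell^2]\subset[0,1].
\]

\begin{lemma}\label{tight}
For each $\eta>0$ there is $C_\eta$ with the following property. If $\|f\|_{V^2_\beta}\le1$, there are at most $C_\eta$ tubes $\mathcal T_i$, of radii $\ell_i$, such that
\[
|f|\le C_\eta\sum_i\ell_i^{-1}1_{\mathcal T_i}+f^*,\qquad\|f^*\|_4\le\eta .
\]
\end{lemma}
\begin{proof}
By \eqref{step} we may assume that $f$ is a wave.

\emph{Step 1: localization in time.} We follow \cite{JKV}. Let $h(t)=\|f(t)\|_4$, and let $k=h^31_E$ for a set of times $E$. The dispersive estimate and Hedberg's inequality give
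\[
\Big(\int_Eh^4\Big)^2\les\iint\frac{k(t)k(t')}{|t-t'|^{1/2}}\les\|k\|_{4/3}^{4/3}\Big(\sup_J|J|^{-1/4}\int_Jk\Big)^{2/3}.
\]
So if $\int_Eh^4\ge\eta$, there is an interval $J$ such that $E\cap J\cap\{h\le C_\eta|J|^{-1/4}\}$ carries at least $1/C_\eta$ of $\int h^4$. Remove this set and repeat; the process stops after boundedly many steps. Now rescale $J$ to $[0,1]$. As $h$ is bounded on the relevant set, it suffices to prove the lemma with $f^*$ small in $L^2_tL^4_x$.

\emph{Step 2: separated frequencies.} Write $f^2=B_{\le\nu_0}(f,f)+\sum_{\nu>\nu_0}B_\nu(f,f)$, where $B_\nu$ localizes the difference of the two input frequencies to size $\nu$. Each $B_\nu$ is an average of products of translates, so it maps $L^4\times L^4$ to $L^2$. We claim that
\begin{equation}\label{Bnu}
\|B_\nu(f,f)\|_{L^1_tL^2_x}\les\nu^{-1/100}.
\end{equation}

Let $P_\square$ be a smooth partition of frequency space into squares of side $\nu/100$. Tao's theorem \cite{Ta} bounds the product of two free waves, with Fourier supports in unit squares at distance $\sim1$, in $L^r_{t,x}$ for $r>5/3$. Interpolate the case $r=7/4$ with the Strichartz bound in $L^{3/2}_tL^3_x$, and rescale. For squares at distance $\sim\nu$ we get
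\[
\|e^{it\De}P_\square f_0\ e^{it\De}P_{\square'}g_0\|_{L^{5/3}_tL^2_x}\les\nu^{-1/5}\|P_\square f_0\|_2\|P_{\square'}g_0\|_2 .
\]
Summing, we obtain \eqref{Bnu} for free waves, with the bound $\nu^{-1/5}$.

Next suppose that $\ep\les\nu^{-20}$. Expand $f(0)=\sum a_z\varphi_z$ in a Gabor frame, with $\sum|a_z|^2\les1$. At a point $(t,x)$, compare all the phases in Lemma \ref{packet} with the phase for $z=(x-2t\xi_\square,\xi_\square)$, where $\xi_\square$ is the centre of $\square$. This gives
\[
|P_\square f|\le|P_\square e^{it\De}f(0)|+h_\square,\qquad\sup_t\sum_\square\|h_\square(t)\|_4^2\les(\ep\nu^2)^2 .
\]
So the bound $\nu^{-1/5}$ persists.

In general, let $\beta'$ be the part of $\beta$ at frequencies $\les\nu^{-20}$. Each of the $O(\log\nu)$ other pieces of $\beta$ is bounded in every $X_v$. Lemma \ref{drift} gives $\|f\|_{V^2_{\beta'}}\les\log\nu$. Apply \eqref{step} with $\eta=\nu^{-1/20}$. The left side of \eqref{Bnu} is then $\les\nu^{-1/10}+\nu^{-1/80}\log^2\nu$, which proves the claim.

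\emph{Step 3: conclusion.} Expand $f$ in the Gabor frame. The packets with $|a_z|>\eta'$ are boundedly many, and Lemma \ref{packet} covers them by tubes up to a small error. Let $f'$ be the sum of the others. For unit squares, $\|P_\square f'\|_\infty\les\eta'$. By orthogonality, $\|B_{\le\nu_0}(f',f')\|_{L^\infty L^2}\le C(\nu_0)\eta'$. With \eqref{Bnu}, this makes $f'$ small in $L^2_tL^4_x$ if we choose first $\nu_0$ and then $\eta'$.
\end{proof}

\subsection{Profiles}
A \emph{frame} is a sequence of tubes, with parameters $(t_n,x_n,\xi_n,\ell_n)$. To view a sequence of functions \emph{in the frame}, apply the translation, scaling and Galilean transformation which take the $n$-th tube to $[0,1]\times B(0,1)$. Then multiply by $e^{i\theta_n(t)}$, where $\theta_n$ is the phase of Lemma \ref{packet} along the axis of the tube.

Two frames are \emph{equivalent} if the transformations between them stay bounded, and \emph{orthogonal} if they diverge. Along a subsequence, each frame is either \emph{fast}, meaning $\ell_n|\xi_n|\to\infty$, or equivalent to a \emph{slow} frame, meaning $\xi_n=0$.

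A bounded sequence in $V^2_{\beta_n}$ is precompact in $L^2_{\rm loc}$ in any frame. By \eqref{step}, it is enough to check this for waves on unit time intervals. The packets whose frequency in the frame exceeds $\nu$ cross a fixed ball in time $O(1/\nu)$. By almost orthogonality they contribute $O(\nu^{-1/2})$ in $L^2_{\rm loc}$. The sum of the others is bounded in $L^\infty_tH^1$, and its time derivative is bounded in $L^1_tH^{-2}_{\rm loc}$.

A limit $f$ is called a \emph{profile}. It is defined on the limit of the rescaled intervals. We say that $f$ \emph{conserves mass} if two conditions hold. First, $\|f(t)\|_2^2$ equals a constant $\m(f)$ for almost every $t$. Second, if the interval is bounded above, every weak limit of $\psi_n(1)$ in the frame has mass $\m(f)$.

\begin{prop}[Decoupling]\label{dec}
An admissible sequence $\psi_n$ has a subsequence with profiles $f^j$, in countably many orthogonal frames, such that $\lim\|\psi_n\|_4^4\le\sum_j\|f^j\|_4^4$. If all the $f^j$ conserve mass, then $\sum_j\m(f^j)\le\limsup\|\psi_n(1)\|_2^2$.
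\end{prop}
\begin{proof}
Apply Lemma \ref{tight} with $\eta=1,\frac12,\frac13,\dots$. Pass to a diagonal subsequence on which any two of the resulting frames are equivalent or orthogonal and all profiles exist. Keep one frame from each class. Outside the sets $\mathcal T_i\cap\{|\psi_n|\le2C_\eta^2/\ell_i\}$ we have $|\psi_n|\le2f^*$. On the union of these sets within one class, bounded convergence applies. This proves the first assertion.

For the second, we carry each profile to time $1$ by a test function.

\emph{Step 1: outgoing test functions.} Suppose that the interval of a profile $f$ is unbounded above. Then $\ell_n\to0$. By Lemma \ref{packet}, the flows $U$ converge strongly in the frame to the free flow. So $e^{-it\De}f(t)$ has finite quadratic variation, and it has a limit $f_+$ of mass $\m(f)$. Choose $\varphi$ close to $f_+$ with $\hat\varphi\in C_c^\infty(\R^2\setminus0)$.

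Translate and rescale the frame to unit size, without the Galilean transformation. Put $\hat\varphi_n=\hat\varphi(\cdot-\xi_n)$. After a finite partition of unity, $N/2\le|\xi|\le2N$ on its support, with $N\gtrsim1$. Use the splitting (H3) for this $N$, and put $s_\mu=b_\mu$ in the range (H2). For $t\ge t_*\gg1$ define
\[
s^\circ=\sum_{\mu\le t^{-3/4}}s_\mu,\qquad\Theta=\int_{t_*}^t\frac x{2t}\cdot s^\circ\Big(t',\frac{t'x}t\Big)dt',\qquad g=\frac{e^{i|x|^2/4t-i\Theta}}{2it}\,\hat\varphi_n\Big(\frac x{2t}\Big).
\]
Then $g(t_*)=e^{it_*\De}\varphi_n+O_{L^2}(1/t_*)$. On the support of $g$, \eqref{X1} gives for $k\ge1$
\[
|\nab^k\Theta|\les t^{-3k/4}+\sum_\mu\big(\mu\min(1,\mu^{-4/3}/t)\big)^k\les t^{-3k/4}.
\]
By the choice of $\Theta$,
\[
L_{s^\circ}g=\frac{e^{i|x|^2/4t}}{2it}(\De+is^\circ\cdot\nab)\big(e^{-i\Theta}\hat\varphi_n(x/2t)\big)=O_{L^2}(t^{-3/2}).
\]
Lemma \ref{LS} shows that $\|g\|_Z\les1$. We claim that, on every subinterval of $\{t\ge t_*\}$,
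\begin{equation}\label{test}
\Big|\iint L_bg\cdot\bar h\Big|+\Big|\iint g\cdot\overline{Vh}\Big|\les t_*^{-1/16}\|h\|_Z .
\end{equation}
The terms containing $V$, $r_\mu$ or $b_{\ge cN}$ are acceptable, because $\|g\|_4+N^{-1}\|\nab g\|_4\les t_*^{-1/4}$.

It remains to treat $s_\mu$ for $t^{-3/4}<\mu<cN$. By nonstationary phase, $\|\nab(g-g_{\sim N})(t)\|_2\les N^{-1}t^{-2}$. So we may localize $g$, and hence $h$, to frequency $\sim N$. For $t\sim R$, the function $g$ is $O(1/R)$ and is supported within $O(R)$ of a ray. Cauchy--Schwarz and (H3) bound the contribution by $(\mu R)^{-1/4}\|h\|_Z$. Summing over $\mu\gtrsim R^{-3/4}$ and dyadic $R\gtrsim t_*$ proves \eqref{test}.

\emph{Step 2: orthogonality.} Take finitely many profiles and their test functions $g^j$. If the interval of $f^j$ is bounded above, let $g^j$ start at time $1$, and let it equal, in the frame, the weak limit of $\psi_n(1)$. By \eqref{test}, the products $\langle\psi_n,g^j\rangle$ and $\langle g^i,g^j\rangle$ vary by $O(t_*^{-1/16})$ in time. For suitable $\varphi$ and $t_*$, both $|\langle\psi_n,g^j\rangle|$ and $\|g^j\|_2^2$ are thus as close as we wish to $\m(f^j)$ at time $1$.

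Suppose that $g^i$ starts no later than $g^j$. Let $t_n'$ be the starting time of $g^j$, in the units of frame $i$. We claim that $\langle g^i,g^j\rangle(t_n')\to0$.

If $t_n'$ is bounded, then $g^i(t_n')$ is precompact in frame $i$, and the claim follows from the orthogonality of the frames. If $t_n'\to\infty$, we use $|g^i|\les1/t$ and $\|(-i\nab-x/2t)g^i\|_{L^2_x}\les t^{-3/4}$. These show that $g^i(t_n')$ has vanishing mass on balls of radius $o(t_n')$, and on frequency balls of radius $o(1)$. Whatever its scale, $g^j$ is initially concentrated on a ball of one of these two kinds. This proves the claim.

Bessel's inequality at time $1$ finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{P1}}

Fix one of the classes $\cS$, $\cD$. Corollary \ref{lin} and subdivision give $\|\psi\|_Y^2\le C(\Ga)\m(\psi)$. So it suffices to bound $\Ga$, and a continuity argument does this for small mass.

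Suppose that $\Ga$ is unbounded in the class. Let $m_c>0$ be the least limit of masses along sequences with $\Ga\to\infty$.

\subsection{Minimal solutions}
Profiles of sequences in $\cD$ belong to $\cD$. For $\cS$, slow profiles belong to $\cS$ by Lemma \ref{slow}, and fast profiles vanish. To see the latter, rotate $\xi_n$ to the $x_1$ axis. Dividing $D_1\psi_2=D_2\psi_1$ by $|\xi_n|$ gives $f_2=0$. Then $\P\div T=0$ gives $\d_1\d_2|f|^2=0$, so $f=0$.

Let $\m(\psi_n)\to m_c$, and suppose that $\Ga\to\infty$ on both sides of times $t_n$. Apply Proposition \ref{dec} on an interval with $\Ga=K$ on each side of $t_n$. The profiles of mass at most $m_c-\eta$ contribute at most $C_\eta$, independently of $K$. For small $\eta$ and $K>C_\eta$, there is therefore exactly one other profile. By Fatou's lemma it carries at most $K$, and hence at least $K-C_\eta$, on each side of $t_n$.

The frames obtained for different $\eta$ and $K$ are equivalent, since each captures more than half of the mass of $\psi_n(t_n)$. Let $\eta\to0$ and $K\to\infty$. After symmetries, a subsequence of $\psi_n$ converges to a solution of mass $m_c$ with $\Ga=\infty$ in both time directions. We call such solutions \emph{minimal}. No mass is lost, so the convergence holds in $C_tL^2_x$ on compact intervals. By the $L^3_tL^6_x$ bound, it also holds in $Y$.

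This compactness applies in particular to sequences of minimal solutions. Divide the lifespan of a minimal solution into consecutive intervals $J_l$, $l\in\mathbb Z$, with $\Ga(J_l)=1$. Put $N_l=|J_l|^{-1/2}$. There are then centres $x_l$ and frequencies $\xi_l$ such that the normalized restrictions $\psi|_{J_l}$ lie in a fixed compact subset of $Y$, and
\begin{equation}\label{par}
N_{l+1}\sim N_l,\qquad|\xi_{l+1}-\xi_l|\les N_l,\qquad\big|x_{l+1}-x_l-2|J_l|\xi_l\big|\les1/N_l .
\end{equation}
In the class $\cS$ we have $\xi_l=0$.

\subsection{A long-time estimate}
Let $\kappa=13$ if $\psi\in\cS$ and $q\ne0$, and $\kappa=1$ otherwise. Call a finite union $J$ of consecutive intervals $J_l$ \emph{$M$-short} if $\sum_JN_l^\kappa\le\delta M^\kappa$. Normalize one of its $\xi_l$ to be zero, and put
\[
z(M)=\|\psi_{>M}\|_{Z(J)},\qquad y(M)=\sup_{\mu\le M,\ v\ge CM}\big\|G_\mu*|\psi_{\le M}|^2\big\|_{X^1_v(J)} .
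\]
We write $\Q(f,g)$ for any smooth Mikhlin multiplier applied to $f\otimes\bar g$. Thus $\nab b$ and $V-|A|^2$ have the form $\Q(\psi,\psi)$. Summing over output frequencies gives
\begin{equation}\label{Qlow}
\|\Q(\psi_{\le M'},\psi_{\le M'})\|_{X_{v_N}}\les M'y(M)\qquad(M'<M\ll N).
\end{equation}

\begin{lemma}\label{long}
Let $\delta$ be small. If $J$ is $M_0$-short and $M\ge M_0$, then
\[
y(M)\les1,\qquad z(M)\les\inf_{t\in J}\|\psi_{>M_0}(t)\|_2+(M_0/M)^2 .
\]
\end{lemma}
\begin{proof}
We choose large constants $C_1,C_2$, then $\La$ large, then $\ep$ small, and then $\delta$. We prove by induction on $M$ that $z(M)\le\ep$ and $y(M)\le C_1$ on every $M$-short interval. Within a fixed finite range of $l$, this is vacuous for small $M$.

Let $M/\La^2\le M'\le M/8$. Divide $J$ into $O((M/M')^\kappa)$ intervals, each either $M'/4$-short or a single $J_l$. On the former, use the induction hypothesis. On the latter, the same bounds follow from compactness, Lemma \ref{LS} and \eqref{X2}. Thus
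\begin{equation}\label{crude}
z(M')\les(M/M')^\kappa\ep,\qquad y(M')\les(M/M')^\kappa C_1 .
\end{equation}
In the class $\cD$, the subintervals have their own frequency centres, at distance $O(\delta M)\ll M'$. Changing the centre moves frequency thresholds by at most a factor $4$, and moves speeds by $O(\delta M)$. So \eqref{crude} holds if $LS_N$ is defined with speed $N/100$. This suffices, as no faster weights occur below.

Put $\mu_1=M/\La$. Let $\eta$ denote quantities of size $O(\La^{-1/2})+C(\La)\ep$. Split $\psi$ at frequency $\mu_1$, and use \eqref{Qlow} with $y(M/C_2)$. This gives
\begin{equation}\label{bil}
\|\,|\psi||g|\,\|_2\le\eta\|g\|_Z\qquad\text{if $g$ has frequency}\gtrsim M .
\end{equation}
The same argument at a lower level gives $\|\,|\psi||\psi_{>\mu_1/8}|\,\|_2\le C(\La)\ep$. Both bounds allow translations of the factors. Note also that $\|A\cdot A_{>\mu}\|_2\les\|\nab A_{>\mu}\|_2$.

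Let $\mathcal U$ be either $V$ or $\nab b$. Split $\psi$ and $A$ at frequency $\mu_1$, and use \eqref{Qlow} and \eqref{Abd}. We obtain $\mathcal U=\mathcal U'+\mathcal U''$, where $\mathcal U'$ has frequency $\les\mu_1$ and
\begin{equation}\label{pot}
\|\mathcal U'\|_{X_{v_N}}\le\eta M\quad(N\gtrsim M),\qquad\|\mathcal U''\|_2\le\eta,\qquad\|\mathcal U_{\gtrsim M}\|_2\le\eta\,z(M/C_2).
\end{equation}
It follows that
\[
\sum_{N\ge M/2}\sum_\om\iint|\F_{N\om}||g_{\sim N}|\le\eta\,z(M/C_2)\|g\|_Z,
\]
and the same holds with $g_{N\om}$. Indeed, for the input $\psi_{>cM}$, treat $\mathcal U'$ by local smoothing and $\mathcal U''$ as in \eqref{LS1}. For the input $\psi_{\le cM}$, only $\mathcal U_{\sim N}$ contributes, and we use \eqref{bil} and the last bound in \eqref{pot}.

Now \eqref{LS2} and the duality argument of Corollary \ref{lin} give
\begin{equation}\label{rec}
z(M)\le C\inf_{t\in J}\|\psi_{>M/8}(t)\|_2+C\eta^{1/2}z(M/C_2).
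\end{equation}
By \eqref{crude} and compactness, the right side is at most $\ep$.

For $y(M)$, it suffices to consider $\mu\le c^2M$ and to apply \eqref{X2} with the drift $b_{<cM}$. The term $V_{<cM}\psi_{\le M}$ drops out, because $V$ is Hermitian. What remains of the forcing is
\[
[P_{\le M},V_{<cM}-ib_{<cM}\cdot\nab]\psi+P_{\le M}\big(V_{\ge cM}\psi-i\div(b_{\ge cM}\psi)\big).
\]
We multiply by $\bar\psi_{\le M}$ and keep only output frequencies $\le\mu$. In the commutator, both factors $\psi$ then have frequency $\sim M$. In the other term, at least one has frequency $\gtrsim M$. By \eqref{bil} and \eqref{pot}, the last term of \eqref{X2} is at most $\eta\,z(M/C_2)^2\le1$. Hence $y(M)\le C_1$, and the induction closes.

Finally, arrange that $C\eta^{1/2}\le C_2^{-2}$ and iterate \eqref{rec}.
\end{proof}

\subsection{The case $q\neq0$}
Here $\psi\in\cS$, and $q=\curl A$ is a fixed nonzero function. Compactness forces $N_l\sim1$ and $|x_l|\les1$. So $\psi$ is global and its time translates are precompact. For large $M$, Lemma \ref{long} gives
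\[
\int_0^t\|\psi_{>M}\|_{L^4_x}^4\,dt'\les1+tM^{-13}.
\]
Time averaging yields a translation invariant probability measure on the closure of the translates. Its expectation satisfies $\mathbb E\int_0^1\|\psi\|_{W^{3,4}}^4dt<\infty$. Lemma \ref{mom} therefore applies almost surely. The tensor $\bar S=\mathbb E\int_0^1S\,dt$ lies in $L^2$, and $\div\bar S=0$ by invariance.

Let $a$ be smooth, radial and convex, equal to $|x|^2/2$ for $|x|\le2$, and affine in $|x|$ for large $|x|$. Put $a_R=R^2a(\cdot/R)$. Test $\div\bar S=0$ against $\nab a_R$, cut off at radius $R'\to\infty$. The cutoff error is $O(R\|\bar S\|_{L^2(|x|\sim R')})$, which tends to zero. So $\int\nab^2a_R:\bar S=0$.

We have $\nab^2a_R\ge\chi(x/R)I$ for a standard cutoff $\chi$. The first term of $S$ is nonnegative, and the quartic terms are integrable. Hence $\int\chi(x/R)\operatorname{tr}\bar S\le o(1)$ as $R\to\infty$. By the trace formula, $\tau=0$ almost surely.

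The equations \eqref{con} are the integrability conditions for the spatial part of \eqref{frame}. We thus obtain a harmonic map $\R^2\to\S^2$ of energy $m_c/2\in(0,4\pi)$. But finite energy harmonic maps have energy in $4\pi\mathbb Z$. This is a contradiction.

\subsection{The remaining cases}
Now $b=0$. The potential $V$ is the real scalar $-p$ in the class $\cS$, and $-\frac12\E\rho$ in the class $\cD$. For a Lipschitz vector field $W$, put respectively
\[
\B_W(\psi)=\int\nab W:(p^2I-2pT),\qquad\B_W(\psi)=\tfrac14\int\rho\,[W_k,\d_k\E]\rho .
\]
For regular solutions this equals $-\int\rho W\cdot\nab V$; in the first case we use \eqref{alg}. We have $|\B_W|\les\|\nab W\|_\infty\|\psi\|_4^4$; in the second case this is Calder\'on's commutator theorem \cite{Ca}. For $W=x$, the two forms are $2\int p^2$ and $-\frac12\int\rho\E\rho$.

\begin{lemma}\label{coer}
If $\|\psi\|_2^2\le8\pi$, then $\frac{19}{10}\|\nab|\psi|\|_2^2+\B_x(\psi)\gtrsim\|\psi\|_4^4$.
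\end{lemma}
\begin{proof}
Since $4\pi/7<1.8$, it suffices to prove that $\int\rho\E\rho\le\frac17\|\nab f\|_2^2$ when $\rho=f^2$ and $\|f\|_2=1$.

The sharp Hausdorff--Young inequality \cite{Be} and H\"older's inequality give $\int\rho^2\le\frac{16}{27\pi}\|\nab f\|_2^2$. By anisotropic scaling, $\int\rho^2\le\frac{32}{27\pi}\|\d_1f\|_2\|\d_2f\|_2$.

On the line, the Hilbert transform satisfies $\int h(\mathcal Hh)^2=\frac13\int h^3$. Nagy's inequality is $\|g\|_6^6\le4\pi^{-2}\|g\|_2^4\|g'\|_2^2$. Hence
\[
\||\d|^{1/2}g^2\|_2^2\le2\|g'\|_2\|g\,\mathcal Hg^2\|_2\le\tfrac4{\sqrt3\pi}\|g\|_2^2\|g'\|_2^2 .
\]
Also $\int(\xi_1^2/|\xi|^2-\frac12)_+d\xi_2=(\frac\pi2-1)|\xi_1|$. Therefore
\[
\int\rho\E\rho\le\frac12\int\rho^2+\frac{\pi-2}{4\pi}\Big(\int\||\d_1|^{1/2}\rho\|_{L^2_{x_1}}dx_2\Big)^2\le0.19\,\|\d_1f\|_2\|\d_2f\|_2+0.07\,\|\d_1f\|_2^2 .
\]
The largest eigenvalue of this quadratic form is less than $0.14<\frac17$.
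\end{proof}

\begin{lemma}[Interaction Morawetz estimate]\label{Mor}
If $M\gg\sum_JN_l$, then
\[
\sum_JN_l\les\sum_{t\in\d J}\big(N_{l(t)}+\|(\nab-i\xi_{l(t)})\psi_{\le M}(t)\|_2\big)+Mz(M/C)^2,\qquad t\in J_{l(t)}.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the weight.} Following the idea of \cite{D1}, we flatten the peaks of $N_l$. For a large integer $m$, put
\[
\tilde N_l=\max_{l-m<i\le l}\ \min_{i\le k<i+m}N_k .
\]
Then $C^{-m}N_l\le\tilde N_l\le N_l$. The superlevel sets of $\tilde N$ consist of the runs of length at least $m$ in those of $N$. So $\tilde N_l\sim N_l$ whenever $\tilde N_{l+1}\ne\tilde N_l$, and
\begin{equation}\label{TV}
\sum_J|\tilde N_{l+1}-\tilde N_l|\les\frac1m\sum_J\tilde N_l+\sum_{t\in\d J}N_{l(t)} .
\end{equation}
Let $n(t)$ pass linearly from $\tilde N_l/R$ to $\tilde N_{l+1}/R$ on $J_l$. Put $a_0=|\cdot|*G$ and $a=n^{-1}a_0(nx)$. The function $a_0$ is convex, and $\nab^2a_0(x)x\cdot x\les1$. Its gradient is bounded and has compact Fourier support.

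Let $w=\psi_{\le M}$, $\Phi=w(x)\otimes w(x')$ and $\d=\nab_x-\nab_{x'}$. Define
\[
\mathcal I=\tfrac12\iint\nab a(x-x')\cdot\Im(\bar\Phi\,\d\Phi),\qquad\mathcal K=\iint\nab^2a(x-x'):\Re(\overline{\d\Phi}\otimes\d\Phi)\ge0 .
\]
Then $|\mathcal I|\les\|(\nab-i\xi)w\|_{L^2_x}$ for every $\xi$. Put $W=\nab a*|w|^2$ and $\psi^\flat=\psi_{\le M/128}$. The mass and momentum identities give
\begin{equation}\label{dI}
\frac{d\mathcal I}{dt}\ge\frac{19}{20}\mathcal K+\B_W(\psi^\flat)-Cn^3-C\frac{\dot n^2}{n^3}+\mathrm{Err}.
\end{equation}
Here the term containing $\d_t\nab a=(\dot n/n)(\nab^2a)x$ was absorbed by Cauchy--Schwarz. The term $\mathrm{Err}$ is the contribution of the nonlinearity, minus $\B_W(\psi^\flat)$.

\emph{Step 2: the truncation error.} Expand $\psi=\psi^\flat+(\psi-\psi^\flat)$ in the quartic terms. The terms with four low factors contribute exactly $-\int|\psi^\flat|^2W\cdot\nab V[\psi^\flat]$. In the class $\cD$ this is $\B_W(\psi^\flat)$.

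In the class $\cS$, the field $\psi^\flat$ is curl free, so \eqref{alg} holds for it. With all quantities formed from $\psi^\flat$, that identity gives
\[
\rho\nab p-\div(2pT-p^2I)=(2T-\rho-2p)\,\P\div T-2F_{l\,\cdot}\Im(\tau\bar\psi^\flat_l).
\]
The quadratic expressions $\P\div T$ and $F_{lk}$ vanish for $\psi$ itself. So for $\psi^\flat$ they can be rewritten with a factor $\psi-\psi^\flat$.

Consequently, $\mathrm{Err}$ is a sum of averages of terms
\[
M\int W'\,\Q(\psi^1,\psi^2)\,\Q(\psi^3,\psi^4).
\]
Here $W'$ is bounded and has frequency $\ll M$. Each $\psi^i$ is the convolution of $\psi$ with a bounded measure. One of the $\psi^i$ has frequency $\gtrsim M$, so a second one may be taken to have frequency $\gtrsim M$ too.

By Lemma \ref{long} and \eqref{Qlow}, a form $\Q$ with one such factor is $O(z(M/C))$ in $L^2$. This settles the case where the two high factors lie in different forms. Suppose that both lie in the second form, and move its multiplier onto $W'\Q(\psi^1,\psi^2)$. The part with an input above $M/C$ is bounded in $L^2$. The other part is pointwise at most
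\[
C\sum_{\mu,\mu'\les M}G_{\min(\mu,\mu')}*|\psi_{\le2M/C}|^2,
\]
which has $X_{v_N}$ norm $\les M$ for $N\gtrsim M$. In all cases, $|\int_J\mathrm{Err}|\les Mz(M/C)^2$.

\emph{Step 3: the main terms.} Normalize $J_l$, divide the first three terms on the right of \eqref{dI} by $n$, and let $R$ and $M/N_l$ tend to infinity. By compactness, $w$ and $\psi^\flat$ converge in $Y$ to a minimal solution $\psi$. The matrices $\nab^2a/n$ are bounded and converge locally uniformly to $\nab^2a_0(0)$, a positive multiple of the identity.

The diamagnetic inequality gives $\iint|\d(\psi\otimes\psi)|^2\ge2m_c\|\nab|\psi|\|_2^2$. By lower semicontinuity and Lemma \ref{coer}, the three terms therefore contribute at least $c_0\tilde N_l/R$ on $J_l$, once $R$ and $M/N_l$ are large. Here $c_0$ and $R$ do not depend on $m$.

Finally, $\int_{J_l}\dot n^2/n^3\les R|\tilde N_{l+1}-\tilde N_l|$. Choose $m\gg R^2$, use \eqref{TV}, and integrate \eqref{dI}.
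\end{proof}

We now reach a contradiction in three steps.

\emph{(a) We have $\sum_JN_l\les\max_JN_l$.} Otherwise, take intervals on which the ratio tends to infinity. Let $M_0\sim\delta^{-1}\sum_JN_l$ and $M=LM_0$. Lemmas \ref{long} and \ref{Mor} and compactness give $M_0\les o(M)+M/L^2$. This is false for a large fixed $L$.

\emph{(b) No minimal solution has $N_l$ bounded on $\mathbb Z$.} Otherwise $\sum_{\mathbb Z}N_l<\infty$ by (a). Fix $M_0$ such that all $J$ are $M_0$-short, and let $J$ exhaust the lifespan. The boundary terms in both lemmas tend to zero. Hence $\sum N_l\les M(M_0/M)^4$ for all large $M$, which is absurd.

\emph{(c) Exclusion of self-similar solutions.} By (b) and compactness, there is $L$ such that every $l$ has some $l'$ with $|l'-l|\le L$ and $N_{l'}\ge2N_l$. Iterating gives a path of distinct indices with bounded steps. It tends to $+\infty$ or to $-\infty$. The two cases are treated alike, and we take the first. Passing to a limit along the path, we obtain a minimal solution with
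\[
N_{l'}\gtrsim2^{(l'-l)/L}N_l\qquad\text{for all }l'\ge l .
\]
Its forward lifespan ends at a finite time $T$. By \eqref{par}, we may arrange that $|\xi_l|\les N_l$, and that $x_l\to0$ as $l\to+\infty$. Then $\rho\rightharpoonup m_c\delta_0$ as $t\to T$.

Lemma \ref{long}, applied to intervals reaching towards $l=-\infty$, gives $\|\nab\psi(t)\|_2\les N_l$ on $J_l$. The mass identity with weight $\min(|x|,R)^2$, and $R\to\infty$, then gives
\[
\|x\psi(t)\|_2\le2\int_t^T\|\nab\psi(t')\|_2\,dt'\les1/N_l .
\]
So $\int x\cdot j$ is bounded. Its derivative is $2\|\nab\psi\|_2^2+\B_x(\psi)\gtrsim\|\psi(t)\|_4^4$. This contradicts $\Ga=\infty$ and proves Proposition \ref{P1}. \qed

\section{Proof of Proposition \ref{P2} and Theorem \ref{main}}

Let $\psi_n$ be the admissible sequence obtained by rescaling $I_n$ to $[0,1]$. Fix a frame, and translate and rescale it to unit size. On bounded time windows, including those which reach back before $a_n$, the quantity $\Ga$ is bounded and $\Dis\to0$. We pass to subsequences freely.

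We first use Proposition \ref{P1} to improve the bound for the drift.

\begin{lemma}\label{kick}
Let $J$ be a bounded window in the rescaled $I_n$, and let $N=N_n\to\infty$. Put $\sigma_\mu=\lim_n\|s^N_\mu\|_{X_{v_N}(J)}$, with the splitting of Proposition \ref{split} for $a=a_n$. Then $\sum_\mu\sigma_\mu\les1$, independently of $K$ and $J$.
\end{lemma}
\begin{proof}
We use \eqref{s1}. By \eqref{dsum} we can pass to the limit there. By monotone convergence, it then suffices to show that $\sum_\la\lim_nd_\la(J^\sigma)\les1$, uniformly in $\sigma$ and in the finite range of summation.

The terms of $d_\la$ which involve a space-time norm of $u$ tend to zero. The first term is controlled by its value at one time and by the other terms. It remains to bound $\F_{\la\om}\cdot\bar\psi_{\la\om}$ and $\d_tA_\la\cdot A_\la$ in $L^1$.

In these products the first factor is bounded in $L^{4/3}$. So the region where the second factor is below $\eta$ contributes $O(\eta^{1/2})$, with a constant independent of $n$ and $\eta$. The supremum in time of the second factor is bounded in $L^2_x$ and uniformly Lipschitz. Hence the remaining region lies over boundedly many unit balls.

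Group these balls into clusters whose mutual distances diverge. By Lemma \ref{slow}, $\psi_n$ converges along each cluster to some $\psi^i\in\cS$, and $\sum_i\m(\psi^i)\le m_0$. The two products converge in $L^1_{\rm loc}$, and the second has limit zero. By \eqref{LS1} and Proposition \ref{P1}, the limit of the first has total norm $\les\m(\psi^i)$. Sum over $i$ and let $\eta\to0$.
\end{proof}

\begin{lemma}[Fast profiles]\label{fast}
A fast profile $f$ conserves mass, and $\|f\|_4^4\les\m(f)^2$ independently of $K$.
\end{lemma}
\begin{proof}
Rotate so that $\xi_n=(N,0)$, with $N\to\infty$. We use the splitting of Proposition \ref{split} for the nearest dyadic number. A tilde denotes evaluation at $x+2t\xi_n$. In the frame, $\psi_n$ becomes a solution of
\begin{equation}\label{fn}
L_{\tilde b}f_n=(N\tilde b_1+\tilde V-\dot\theta_n)f_n .
\end{equation}
We work on a bounded window which starts at a generic time $t_0$. It may end at the final time.

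\emph{Step 1: limits of the coefficients.} We have $\tilde u,\tilde A\to0$ in $L^2_{\rm loc}$. Indeed, the frequencies above $\La$ are $O(1/\La)$ in $L^2$. The others are bounded in $L^2_xL^\infty_t$ by \eqref{Au}, and a ball moving at speed $2N$ covers a given point for a time $O(1/N)$.

As before, \eqref{con} gives $f_2=0$. Hence $\tilde q\rightharpoonup0$ and $\tilde V\rightharpoonup-\frac12(\d_1^2-\d_2^2)\De^{-1}|f|^2$. By \eqref{Au},
\begin{equation}\label{bt}
\widetilde{\d_tb_1}\rightharpoonup-2\d_1\gamma,\qquad\gamma=-\tfrac12\d_2^2\De^{-1}|f|^2 .
\end{equation}
The sum of $\gamma$ and the limit of $\tilde V$ is $-\frac12\E|f|^2$, the potential in \eqref{DS}.

\emph{Step 2: a change of gauge.} Let $\Pi=\sum P_\mu$, summed over $1/\La<\mu\le\La$. With the same range of $\mu$, put
\[
\W_n(t,x_2)=\frac1{2R}\int_{-R}^RN\sum_\mu\tilde s_{\mu,1}\,dx_1,\qquad\Xi_n=\int_{t_0}^t\big(\Pi(N\tilde b_1-\gamma)-\W_n\big)\,dt' .
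\]
By \eqref{X1}, the $\mu$-th term of $\W_n$ has $L^1_tL^\infty_x$ norm $\les\sigma_\mu+o(1)$.

We have $2N\d_1\tilde b=\d_t\tilde b-\widetilde{\d_tb}$. So Step 1 shows that $\d_1\Xi_n\to0$ locally, for almost every $t$. The mean of $\Xi_n$ over $|x_1|\le R$ involves only $Nr_\mu$ and $\gamma$, which are bounded in $L^2$. It is therefore $O_\La(R^{-1/2})$.

Let $\La=\La_n$ and $R=R_n\gg\La_n$ tend to infinity slowly enough. Then $\Xi_n\to0$ in $L^r_tC^k_{\rm loc}$ for all finite $r,k$. Also $\|\W_n\|_{L^1L^\infty}\les1$ by Lemma \ref{kick}, and the tails of the sum defining $\W_n$ are uniformly small. For any times $t_n$, the sequence $\Xi_n(t_n)$ is precompact in $L^2_{\rm loc}$. Indeed, its parts coming from $s_\mu$ are smooth and uniformly summable, and the rest converges by the slow choice of $\La_n$.

Replace $\dot\theta_n$ by $NP_{\le1/\La}\tilde b_1(t,0)$. By (H3), Lemma \ref{kick} and \eqref{r1}, this changes the phase by a sequence of bounded variation. So it only multiplies $f$ by a unimodular function of time. We claim that
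\begin{equation}\label{gauged}
(i\d_t+\De-\W_n)(e^{i\Xi_n}f_n)=-\tfrac12\E(|f|^2)f+o(1),
\end{equation}
when tested against any sequence bounded in $BV_t(C_c^\infty)$. We check the terms of \eqref{fn} in turn.
\begin{itemize}
\item The terms containing $\nab\Xi_n$ or $\tilde b\cdot\nab$ tend to zero.
\item The terms containing $\tilde V$ and $\Pi\gamma$ converge to the right side of \eqref{gauged}, because $f_n\to f$ in $L^2_{\rm loc}$.
\item The frequencies of $N\tilde b_1$ below $1/\La$, minus $\dot\theta_n$, are $O(1/\La)$ in $L^1_tL^\infty_{\rm loc}$, by \eqref{X1} applied to their gradient.
\item Above $\La$, the parts $N\sum r_\mu$ and $Nb_{\ge cN}$ tend weakly to zero in $L^2$.
\item Above $\La$, the part $Ns_\mu$ contributes $O(\mu^{-1/4})$, by \eqref{s2} and local smoothing as in \eqref{test}.
\end{itemize}

\emph{Step 3: comparison.} Let $h_n$ solve \eqref{gauged} without the error term, with $h_n(t_0)=f(t_0)$. Up to a small error in $L^1_tL^\infty_x$, the potential $\W_n$ has bounded frequency. For such potentials the linear flow preserves bounded sets of Schwartz functions. This has two consequences. The functions $h_n(t)$ lie in a compact subset of $L^2$. And testing \eqref{gauged} against backward solutions gives
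\[
e^{i\Xi_n(t_n)}f_n(t_n)-h_n(t_n)\rightharpoonup0\qquad\text{for any }t_n .
\]
So $h_n(t)\to f(t)$ in $L^2$ for almost every $t$. By the Strichartz estimates and interpolation, $h_n\to f$ in $L^4$. Thus
\[
(i\d_t+\De)h_n=\big(-\tfrac12\E|h_n|^2+\W_n\big)h_n+o_{L^{4/3}}(1).
\]
The potential is real, so $\|h_n(t)\|_2$ is asymptotically constant. As $\Xi_n(t_n)$ is precompact, $f$ conserves mass, also at the final time.

By Proposition \ref{P1}, solutions of \eqref{DS} with mass at most $m_0$ are global and uniformly bounded in $L^4$. The standard stability lemma \cite{TVZ} uses only the trilinear bound $L^4\times L^4\times L^4\to L^{4/3}$. It gives $\|h_n\|_4\les1$ on each interval where $\|\W_n\|_{L^1L^\infty}$ is small enough. The window is a union of $O(1)$ such intervals, independently of $K$. Hence $\|h_n\|_4\les1$. The Strichartz estimates for the equation, regarded as linear in $h_n$, now give $\|f\|_4^2\les\m(f)$.
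\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Apply Proposition \ref{dec} along a subsequence which realizes the upper limit. Slow profiles lie in $\cS$ by Lemma \ref{slow}, and Proposition \ref{P1} applies to them. Fast profiles are covered by Lemma \ref{fast}. All profiles conserve mass, so
\[
\limsup\Ga(I_n)\le\sum_j\|f^j\|_4^4\les\sum_j\m(f^j)^2\le m_0^2,
\]
with a constant independent of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the space-time bound.} Suppose that $\Ga([0,T_*))=\infty$. Fix $K>K_*$ and $0<t_0<T_*/2$. Let $\alpha$ be the infimum of $|I|/\min I$ over the intervals $I\subset[t_0,T_*)$ with $\Ga(I)=K$.

If $\alpha=0$, let $I_n=[a_n,b_n]$ minimize this ratio within $[t_0,t_n]$, where $t_n\uparrow T_*$. Then $a_n\to T_*$. By minimality, $\Ga(J)\le K$ whenever $J\subset[a_n/2,b_n]$ and $|J|<|I_n|/2$. Proposition \ref{P2} gives $K\le K_*$, a contradiction.

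If $\alpha>0$, then $T_*=\infty$, and $\Ga([a/2,a])$ is bounded in $a$. Proposition \ref{P2} applies to any intervals with $\Ga(I_n)=K$ and $a_n\to\infty$. It gives the same contradiction.

\emph{Step 2: regularity.} Since $\Ga([0,T_*))<\infty$, we can sum \eqref{s1} and \eqref{r1} over all $\mu$. So Corollary \ref{lin} applies on compact subintervals of $[t_1,T_*)$, for $t_1$ close to $T_*$. Put
\[
Y_k=\|\nab^k\psi\|_Y+\|\nab^ku\|_{L^\infty L^2}+\|\nab^{k+1}u\|_2 .
\]
The Moser product estimates give $\|\nab^{k+1}b\|_2+\|\nab^kV\|_{L^2+L^{4/3}L^4}\les Y_k$ and
\[
\|[\nab^k,b\cdot\nab]\psi\|_{4/3}\les\|\nab b\|_2\|\nab^k\psi\|_4+\|\nab^{k+1}b\|_2\|\psi\|_4 .
\]
Hence $\|L_b\nab^k\psi\|_{Y'}+\|\nab^k(T+u\otimes u)\|_2\le o(1)Y_k$ as $t_1\to T_*$. Corollary \ref{lin} and the energy estimate for the heat equation bound $Y_k$ by the data at $t_1$. By \eqref{frame} and the conservation of $\|\phi-Q\|_2$, all Sobolev norms of $(u,\phi-Q)$ are bounded. Thus $T_*=\infty$.

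\emph{Step 3: asymptotics.} By Lemma \ref{drift} and \eqref{Vbd}, $e^{-it\De}\psi(t)$ has finite quadratic variation. It therefore has a limit $\psi_+$ in $L^2$, and by interpolation in every $H^k$. Consequently $\|\nab\phi(t)\|_4\to0$, and so $\|\phi(t)-Q\|_\infty\to0$.

Choose $t_n\to\infty$ with $t_n\|\nab u(t_n)\|_2^2\to0$. Split $u(t_n)$ at frequency $\eta t_n^{-1/2}$ and use \eqref{uL1}. This shows that $\|u(t_n)\|_2\to0$. Since $E(t)$ and $\|\psi(t)\|_2$ converge, $u(t)\to0$ in $L^2$, and hence in every $H^k$.

It remains to treat the frame. Take a smooth frame on $\S^2$ near $Q$ whose connection form vanishes at $Q$. For large $t$, let $e'$ be its pullback by $\phi$, with connection $A'_\alpha$. Then $|A'|\les|\phi-Q||\nab\phi|$, so $A'(t)\to0$ in $L^{3/2}\cap L^3$.

Write $e=e^{i\chi}e'$. Then $\d_\alpha\chi=A'_\alpha-A_\alpha$, so $\chi=\De^{-1}\div A'+\theta(t)$. All the other terms in the equation for $\d_t\chi$ lie in $L^4_x$, so $\theta$ is constant. Therefore $e(t)$ converges uniformly to a constant $v_\infty+iw_\infty$. Now \eqref{frame} gives \eqref{scat} in $L^2$, and interpolation gives it in $H^k$.
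\end{proof}

\end{document}
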